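\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}
\newcommand{\en}{\mathfrak e}\newcommand{\up}{{\Uparrow}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ran}{ran}\DeclareMathOperator{\tr}{tr}

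\begin{document}

\title[Low-temperature dynamics of the Heisenberg ferromagnetic chain]
{Low-temperature dynamics of the quantum Heisenberg ferromagnetic chain:
convergence to the Landau--Lifshitz flow with Brownian data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the scaling limit of the real-time dynamics of the infinite quantum
Heisenberg ferromagnetic chain in thermal equilibrium. As the temperature $T$ tends
to zero, all multi-time correlation functions of the magnetization, on lengths
$T^{-1}$ and times $T^{-2}$, converge to those of the Landau--Lifshitz equation
started from Brownian motion on the sphere. The construction and uniqueness of this
flow are part of the result. The theorem holds for every spin, and for a class of
finite-range isotropic ferromagnets, always with the same limit. It proves dynamic
scaling with exponent $z=2$ for the structure factor. In the scaling function, free
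spin waves are recovered precisely when the momentum is large compared with $T$.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction.}
Spin-wave theory describes a ferromagnet at low energy as a gas of free magnons.
Several of its thermodynamic predictions are now theorems. The leading term of the
free energy is known in dimensions three, one and two \cite{CGS,NS,Kli}, and a
recent preprint proves spontaneous magnetization for $d\ge3$ \cite{OAI}. Much less
is known about the time evolution. Kwa\'snicki, Napi\'orkowski, Petrat and
Pietruszka \cite{KNPP} ask on which scales the true evolution is close to the free
one, and give an answer for two magnons on a spin-$\frac12$ ring. In a macroscopic
sample at positive temperature the number of magnons is infinite. In one dimension
they even destroy the order, beyond a length of order $1/T$, so that some nonlinear
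theory must take the place of free spin waves.

For static quantities this theory was identified in the physics literature
\cite{RS,TNS}: a classical field with the law of Brownian motion on the sphere. For
the dynamics one expects scaling in the sense of Halperin and Hohenberg \cite{HH}
with $z=2$, and approximate scaling functions have been computed in \cite{Tak,TK}.
The natural candidate for the exact theory is the Landau--Lifshitz equation with
Brownian initial data. These data have infinite energy on every interval, and the
construction of the flow was posed as an open problem by Angelopoulos, Killip and
Visan \cite{AKV}, who solved an integrable lattice analogue. (The recent preprint
\cite{WN} treats a formally related problem, the cubic Schr\"odinger equation on
the circle with white noise data.)

In this article we construct the flow on the line and prove that it is the
low-temperature limit of the quantum dynamics. The closest earlier results we know
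are of two kinds. Landau--Lifshitz equations were derived from quantum spins in
mean-field and large-spin limits \cite{MPS,FKL}. Time-dependent correlations of
nonlinear Schr\"odinger flows with Gibbs data were derived from confined Bose gases
whose coupling is scaled with the temperature \cite{FKSS,NZZ}. Here the Hamiltonian
and the spin are fixed, the volume is infinite, and the only small parameter is $T$.

\subsection{Ferromagnetic chains and the Landau--Lifshitz equation.}
Fix $S\in\{\frac12,1,\frac32,\dots\}$. Each site $x\in\Z$ carries $\CC^{2S+1}$ with
spin operators $S_x=(S_x^1,S_x^2,S_x^3)$, and we put $s_x=S_x/S$. For a finite
interval $W$ let $P_W$ be the projection onto the maximal total spin $S|W|$ in $W$.
We consider $H=\sum_x h_x$, where $h_x$ is the translate of an operator $h$ on the
sites $\{0,\dots,q\}$, $q\geq1$, such that
\begin{equation}\label{ass}
h\ge0,\qquad \ker h=\ran P_{[0,q]},\qquad
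h\text{ is $SU(2)$-invariant, and real in the $S^3$ product basis.}
\end{equation}
The main example is the Heisenberg chain, $h=S^2-S_0\cdot S_1$. Finite-range
exchange couplings $J(r)\ge0$ with $J(1)>0$ are also covered.

Let $\up$ be the vector with all spins up and $|x\rangle=(2S)^{-1/2}S_x^-\up$. The
magnon dispersion relation is $Dk^2+O(k^4)$, where
\[
D=\sum_{x,y=0}^q xy\,\langle x|h|y\rangle>0 .
\]
For the Heisenberg chain $D=S$. Let $\alpha_t$ be the time evolution of the
infinite chain and $\omega=\omega_\beta$ its KMS state at inverse temperature
$\beta$. This state is unique \cite{Ara}. Hence it is the limit of the Gibbs states
of long open or periodic chains, and it is invariant under translations and spin
rotations. We set
\[
\ell=SD\beta,\qquad M_r(f)=\frac1r\sum_{x\in\Z}f(x/r)\cdot s_x,\qquad
M(f,t)=\alpha_{\ell^2t/D}\big(M_\ell(f)\big),\qquad f\in C_c^\infty(\R;\R^3).
\]

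On the classical side, let $\mu$ be the law on $C(\R;\Sp)$ of stationary Brownian
motion $x\mapsto m(x)$ on the unit sphere, with generator $\frac12\Delta$ and
uniform marginals. Write
\[
\scp fm=\int f\cdot m\,dx,\qquad dJ=m\times dm,\qquad J(f)=\int f\cdot dJ\in L^2(\mu),
\]
where the last integral is an It\^o integral. The Landau--Lifshitz equation is
\begin{equation}\label{LL}
\partial_tm=m\times\partial_x^2m=\partial_x(m\times\partial_xm).
\end{equation}

\begin{definition}
An \emph{equilibrium solution} of \eqref{LL} is a process $(m_t)_{t\in\R}$ with
values in $C(\R;\Sp)$, continuous in probability, such that each $m_t$ has law
$\mu$ and, as an identity in $L^2$,
\[
\scp f{m_t}-\scp f{m_0}=-\int_0^tJ(f')(m_s)\,ds\qquad
\text{for all }f\in C_c^\infty(\R;\R^3),\ t\in\R .
\]
\end{definition}

\subsection{Main result.}
\begin{theorem}\label{main}
Equation \eqref{LL} has an equilibrium solution, and it is almost surely determined
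by $m_0$. For every $S$, every $h$ satisfying \eqref{ass}, every $n\ge1$ and all
$f_1,\dots,f_n\in C_c^\infty(\R;\R^3)$,
\begin{equation}\label{conv}
\lim_{\beta\to\infty}\omega_\beta\big(M(f_1,t_1)\cdots M(f_n,t_n)\big)
=\E\big[\scp{f_1}{m_{t_1}}\cdots\scp{f_n}{m_{t_n}}\big],
\end{equation}
locally uniformly in $(t_1,\dots,t_n)\in\R^n$.
\end{theorem}

The theorem is proved in Section \ref{sec:proof}. To compare it with spin-wave
theory, define the rescaled dynamical structure factor $\Sigma_\beta$, a finite
measure on $[-\pi\ell,\pi\ell)\times\R$, and a probability measure $\Sigma$ on
$\R^2$, by
\[
\omega_\beta\big(\alpha_{\ell^2t/D}(s_x)\cdot s_0\big)
=\int e^{i(kx/\ell-\nu t)}\,d\Sigma_\beta,
\qquad \E[m_t(x)\cdot m_0(0)]=\int e^{i(kx-\nu t)}\,d\Sigma .
\]
Since $\E[m(x)\cdot m(0)]=e^{-|x|}$, we can write
$d\Sigma=\Sigma^k(d\nu)\,dk/(\pi(1+k^2))$ with probability measures $\Sigma^k$.
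Free spin waves would give $|\nu|=k^2$.

\begin{corollary}\label{cor}
As $\beta\to\infty$, $\Sigma_\beta$ converges vaguely to $\Sigma$. For almost every
$k$ one has $\int\nu^2\,\Sigma^k(d\nu)=k^2(1+k^2)$ and
\begin{equation}\label{width}
\sqrt{1+k^{-2}}-1\le
\Big(\int\Big(\frac{|\nu|}{k^2}-1\Big)^2\Sigma^k(d\nu)\Big)^{1/2}
\le C\big(|k|^{-1/2}+|k|^{-1}\big).
\end{equation}
\end{corollary}

\begin{remark}
(a) The model enters the limit only through the units $\ell$ and $\ell^2/D$. For
the Heisenberg chain these are $S^2/T$ and $S^3/T^2$. The quantum chain need not be
integrable.

(b) By \eqref{width}, the relative deviation from the free magnon frequency is
small if and only if the momentum is large in units of $1/\ell$.

(c) The times in \eqref{conv} need not be ordered. In particular
$[M(f,t),M(g,0)]\to0$ in mean square. The theorem also covers the nonstationary
states $\omega_\beta(A^*\,\cdot\,A)/\omega_\beta(A^*A)$, where $A$ is a polynomial
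in the $M_\ell(f)$ with nonzero classical limit.

(d) We obtain no rate of convergence, and we treat zero magnetic field only.
\end{remark}

\subsection{Scaling heuristics.}
The following motivates the scales and is not used in the proofs. A product of
coherent states with slowly varying direction $m$ has energy
$\frac{SD}2\int|\partial_xm|^2$. In units of $\ell$ its Boltzmann weight is
$\exp(-\frac12\int|\partial_xm|^2)$, the formal density of $\mu$. Modes of
wavelength $\ell$ have frequency $D/\ell^2\ll T$, so they should be classical.
However, they carry an energy of order $T^2$ per site, whereas the quantum modes of
wavelength $T^{-1/2}$ carry $T^{3/2}$. The field we follow is therefore invisible in
the leading term of the energy, and one has to show that the dominant modes do not
affect it for times of order $T^{-2}$.

\subsection{Organization of the article and strategy of proof.}
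Section \ref{sec:static} proves \eqref{conv} at equal times. The KMS condition
gives an integration by parts formula for the spin current, a quantum version of
the classical KMS condition \cite{GV}. To relate the current to the gradient of the
magnetization we use the time derivative of a truncation of
$\sum_{x<y}S_x\times S_y$, the nonlocal charge known from Yangian symmetry
\cite{Ber}. This gives a closed system of equations for the correlation functions.

Section \ref{sec:classical} shows that the Liouville operator of \eqref{LL} is
essentially skew-adjoint on polynomials. We approximate it by a B\"acklund
transformation which commutes with it and preserves $\mu$. The use of commuting
approximations for rough invariant measures is due to Killip, Murphy and Visan
\cite{KMV}. B\"acklund transformations appear as time steps for \eqref{LL} in
\cite{Hof,PSW}. Our invariance proof is a reversal argument of the type used for
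Burke's theorem \cite{OY}; see \cite{CS} for related ideas in discrete integrable
systems. One computation is postponed to Appendix \ref{app}.

In Section \ref{sec:proof} we prove that the quantum generators converge on
polynomials, and conclude by Trotter's argument for varying Hilbert spaces
\cite{Tro,KS}.

\smallskip
\noindent\textbf{Notation.} Constants $C$ may depend on $S$, $h$ and fixed test
functions, but not on $\beta$. The standard basis of $\R^3$ is $(\mathbf e_a)$. For
a vector of operators, $A^\pm=A^1\pm iA^2$. We write $\dot A=\frac iD[H,A]$, and
$(\cF_x)$ is the filtration of $m$. For random variables, $\|\cdot\|$ and $O(\cdot)$
refer to the $L^2$ norm.

\section{Reduction to the classical equilibrium state}\label{sec:static}

The goal of this section is the following statement.

\begin{proposition}\label{static}
$\omega_\beta(M_\ell(f_1)\cdots M_\ell(f_n))\to\E[\scp{f_1}m\cdots\scp{f_n}m]$ as
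$\beta\to\infty$.
\end{proposition}

\subsection{Brownian motion on the sphere}
In It\^o form,
\begin{equation}\label{ito}
dm=dJ\times m-m\,dx,\qquad d\langle J^a,J^b\rangle=(\delta_{ab}-m^am^b)\,dx .
\end{equation}
Let $\cP$ be the algebra of complex polynomials in the variables $\scp fm$. It is
dense in $L^2(\mu)$. Let $\cD_x=(\cD_x^a)_{a=1}^3$ be the derivations which rotate
the path to the right of $x$, that is,
$\cD^a_xm(y)=1_{y>x}\,\mathbf e_a\times m(y)$.

\begin{lemma}\label{bm}
Let $G=m^{a_1}(x_1)\cdots m^{a_n}(x_n)$ or $G\in\cP$. If $g$ is bounded, adapted and
supported in a fixed compact set, then
$\E[G\int g\cdot dJ]=\int\E[g(x)\cdot\cD_xG]\,dx$. In the sense of distributions,
\begin{equation}\label{system}
\partial_x\E[G\,m(x)]=-\E[G\,m(x)]+\E[\cD_xG\times m(x)].
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat the product. Split it as $G_<G_>$ according to whether
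$x_i\le x$ or $x_i>x$. Then $\E[G|\cF_x]=G_<\,v(x,m(x))$, with $v$ smooth between
the points $x_i$. By \eqref{ito} this martingale has differential
$G_<(m\times\nabla v)\cdot dJ$. By rotation covariance,
$m\times\nabla v=\E[\cD_xG_>|\cF_x]$. This vector is orthogonal to $m(x)$, so the
It\^o isometry gives the first claim. Applying it to $m\times g$, with $g$
deterministic, gives \eqref{system}.
\end{proof}

\subsection{The energy and the spin current}
Put $\en=\omega(h)$.

\begin{lemma}\label{energy}
We have $\beta\en\to0$ as $\beta\to\infty$, and $\omega(1-P_W)\le C|W|^4\en$ for
$|W|>q$.
\end{lemma}

\begin{proof}
Realize each spin as the symmetric subspace of $2S$ spins $\frac12$. Then $P_W$ is
the average over all permutations of the spins $\frac12$ in $W$. Each permutation is
a product of at most $C|W|^2$ transpositions $\pi_i$, each acting inside the support
of some $h_x$ contained in $W$. By \eqref{ass},
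$\|(1-\pi_i)\psi\|\le C\|h_x^{1/2}\psi\|$. Since
$\|(1-\pi_1\cdots\pi_k)\psi\|\le\sum_i\|(1-\pi_i)\psi\|$, the second claim follows.
We also see that the Hamiltonian $H_n$ of an open chain of $n>q$ sites has a kernel
of dimension $2Sn+1$.

Let $Z_N$ be the partition function of a ring whose length $N$ is a multiple of $n$.
As $\log Z_N$ is convex and nonnegative, the mean energy is at most
$\frac2\beta\log Z_N(\beta/2)$. Dropping the terms between blocks of length $n$ and
letting $N\to\infty$ gives $\beta\en\le\frac2n\log\tr e^{-\beta H_n/2}$. Let
$\beta\to\infty$ and then $n\to\infty$.
\end{proof}

The spin current is
\[
j_z=\frac iD\sum_{x=z-q+1}^{z}\Big[h_x,\sum_{y\le z}s_y\Big],\qquad\text{so that}
\qquad \dot s_z=j_z-j_{z-1}.
\]
For the Heisenberg chain $j_z=s_z\times s_{z+1}$. The next lemma is the quantum form
of the identity $(m\times m')\times m=m'$.

\begin{lemma}\label{const}
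There are real numbers $(c_v)_{|v|\le q}$ with $\sum c_v=0$ and $\sum vc_v=1$ such
that the following holds. If $|y-z|>q$ and the interval $W$ contains $y$ and
$[z-q,z+q]$, then
\[
E_{z,y}:=j_z\times s_y-\sum_vc_vs_{z+v}\qquad\text{satisfies}\qquad
E_{z,y}=(1-P_W)E_{z,y}(1-P_W).
\]
\end{lemma}

\begin{proof}
The function $a(x-y)=\langle x|H|y\rangle$ is real and even, with $\sum a(u)=0$ and
$\sum u^2a(u)=-2D$. Hence $c_v=-D^{-1}\sum_{u\ge v}a(u)$ has the stated sums. From
$h_x\up=0$ we get $j_z^+\up=j_z^3\up=0$ and $j_z^-\up=-i\sum c_vs^-_{z+v}\up$. For
commuting vectors,
\[
(A\times B)^\pm=\mp i(A^\pm B^3-A^3B^\pm),\qquad
(A\times B)^3=\tfrac i2(A^+B^--A^-B^+).
\]
Thus all components of $E_{z,y}$ annihilate $\up$. As $E_{z,y}$ transforms as a
vector, they annihilate all rotations of $\up$, and these span $\ran P_W$. The
Cartesian components are self-adjoint, which gives the claim.
\end{proof}

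\subsection{Quantum integration by parts}
Let $(\mathcal H_\beta,\Omega)$ be the GNS space and vector of $\omega$, and define
$K$ by $e^{itK}A\Omega=\alpha_t(A)\Omega$. The KMS condition says that
$\|e^{-\beta K/2}A\Omega\|^2=\omega(AA^*)$; see \cite{BR}. The Duhamel inner product
\cite{DLS} is
\[
(A,B)=\scp{w(\beta K)A\Omega}{w(\beta K)B\Omega},\qquad
w(\zeta)=\Big(\frac{1-e^{-\zeta}}{\zeta}\Big)^{1/2}.
\]
For local $A,B$, put $\cE(A)=\omega([A^*,[H,A]])=\cE(A^*)$. The KMS condition gives
\begin{equation}\label{kms}
\beta\,(A,[H,B])=\omega([A^*,B]),\qquad
\|\beta Kw(\beta K)A\Omega\|^2=\beta\,\cE(A).
\end{equation}
Since $|w(\zeta)^{-2}-1|\le|\zeta|$, it follows that
\begin{equation}\label{duh}
|\omega(A^*B)-(A,B)|^2\le\beta\,\cE(A)\,(B,B).
\end{equation}
The same formulas hold for the Gibbs state of a finite open chain.

\begin{definition}
Let $1\le b\le r$. An operator depending on these parameters is \emph{regular} if it
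is a sum of boundedly many terms
$r^{-n}\sum_{\mathbf z\in\Z^n}\phi(\mathbf z)\,s^{a_1}_{z_1}\cdots s^{a_n}_{z_n}$
with $n\le C$, $|\phi|\le C$ and $\operatorname{supp}\phi\subset[-Cr,Cr]^n$, for
which
\[
\lambda_x:=r^{1-n}\sum_{i=1}^n\ \sum_{\mathbf z:\,|z_i-x|\le q}
|\nabla_i\phi(\mathbf z)|\qquad\text{satisfies}\qquad
\sup_x\lambda_x\le\frac Cb,\quad\sum_x\lambda_x\le C .
\]
Here $\nabla_i$ is the forward difference in $z_i$.
\end{definition}

Regular operators are bounded, they include the $M_r(f)$, and they are closed under
products and adjoints. On local operators we define
$\cD^a_zQ=i[\sum_{y>z}S_y^a,Q]$. Then
$\cD_z^as_y=1_{y>z}\,\mathbf e_a\times s_y$, as in the classical case.

\begin{lemma}\label{ibp}
For regular $Q,Q_1,Q_2$ we have $\cE(Q)\le Cr^{-2}(b^{-1}+\en^{1/2})$ and, uniformly
in $z$,
\[
\omega(Q_1j_zQ_2)=\ell^{-1}\omega\big(\cD_z(Q_1Q_2)\big)
+O\big(r^{-1}(b^{-1/2}+\en^{1/4})\big).
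\]
\end{lemma}

\begin{proof}
If $B$ acts on boundedly many sites, then $\|[B,Q]\|\le C\|B\|/r$. Let
$v_x=h_x^{1/2}$ and $\Gamma_x=[v_x,Q]$. Expand $\Gamma_x$ by the Leibniz rule. Since
$v_x$ commutes with the total spin, in the $i$-th term we may subtract from $\phi$
its value at $z_i=x$. So $\Gamma_x$ is a sum of operators, each on boundedly many
sites, whose norms add up to at most $C\lambda_x/r$. In particular
$\|[Q^*,\Gamma_x]\|\le C\lambda_x/r^2$. Now
\[
[Q^*,[h_x,Q]]=\Gamma_x^*\Gamma_x+\Gamma_x\Gamma_x^*
+v_x[Q^*,\Gamma_x]+[Q^*,\Gamma_x]v_x
\]
and $\|v_x\Omega\|^2=\en$. Hence
$\cE(Q)\le Cr^{-2}\sum_x(\lambda_x^2+\lambda_x\en^{1/2})$, which is the first claim.

Each component of $j_z$ is a sum of $q$ terms $v_xB+B^*v_x$, with $B$ bounded and
supported near $z$. In $\omega(Q_1[j_z,Q_2])$, the terms containing $[v_x,Q_2]$ are
$O(1/(rb))$. The others contain a commutator of norm $O(1/r)$ and a factor $v_x$,
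which we move onto $\Omega$, commuting it through $Q_1$ if necessary. Thus
$\omega(Q_1[j_z,Q_2])=O(r^{-1}(b^{-1}+\en^{1/2}))$, and it remains to treat
$\omega(Qj_z)$ with $Q=Q_1Q_2$.

On a long open chain, $j_z=-\frac i{SD}[H,\sum_{y>z}S_y]$. By \eqref{kms},
$(A,j^a_z)=\ell^{-1}\omega(\cD^a_zA^*)$, and in particular
$(j_z^a,j_z^a)\le C/\beta$. So \eqref{duh} gives
$|\omega(Qj_z)-\ell^{-1}\omega(\cD_zQ)|\le C\cE(Q)^{1/2}$. This inequality involves
only local observables, so it passes to the infinite chain.
\end{proof}

\subsection{Equations for the correlation functions}
Fix a smooth, odd, nondecreasing function $\theta$ with $\theta=0$ on $[0,1]$ and
$\theta=1$ on $[2,\infty)$. Then
\[
\rho_a(u)=\tfrac12\big(\theta(u/a)-\theta((u-1)/a)\big)
\]
is a probability distribution on $\Z$, with mass $\frac12$ on $u>0$.

\begin{proposition}\label{key}
Let $G=M_r(f_1)\cdots M_r(f_n)$, $g\in C_c^\infty(\R;\R^3)$, $g_z=g(z/r)$ and
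$0<\delta\le1$. Put $\eta=r^{-1/10}+(r\en)^{1/10}$. For large $\beta$ and
$r_0(\delta)\le r\le\ell$,
\[
\omega\big(G\,M_r(g')\big)=-\frac1\ell\sum_{z,y}\rho_{\delta r}(y-z)\,
\omega\big(\cD_z\cdot(G\,s_y\times g_z)\big)
+O\Big(\frac{\delta r}\ell\Big)+O_\delta(\eta).
\]
Only the constant in the last term depends on $\delta$.
\end{proposition}

\begin{proof}
By Lemma \ref{energy} we may assume $r\en\le1$. Set $a=\delta r$ and
$b=2q+2+\min\{r,(r\en)^{-1}\}^{1/5}$. Then $b\le a$ for $r\ge r_0(\delta)$, and
\begin{equation}\label{errors}
b^4(r\en+r^{-3})+b/r+b^{-1/2}+\en^{1/4}\le C\eta .
\end{equation}
Define
\[
Y=\sum_{z,y}\kappa(y-z)\,g_z\cdot(s_z\times s_y),\qquad
\kappa(u)=\tfrac12\big(\theta(u/b)-\theta(u/a)\big).
\]
The function $\kappa$ is odd and supported in $b\le|u|\le2a$. In particular, the two
factors in each cross product below have disjoint supports. Exchanging $z$ and $y$
in one term and summing by parts,
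\[
\dot Y=\sum_{z,y}\kappa(y-z)(g_z+g_y)\cdot(\dot s_z\times s_y)
=\sum_{z,y}\big[\rho_b(y-z)(g_z+g_y)-V_{z,y}\big]\cdot(j_z\times s_y),
\]
where $V_{z,y}=\rho_a(y-z)(g_z+g_y)+\kappa(y-z-1)(g_{z+1}-g_z)$. Stationarity gives
$\omega(G\dot Y)=-\omega(\dot GY)$. With $Q_z=\sum_ys_y\times V_{z,y}$ this reads
\begin{equation}\label{yangian}
\sum_{z,y}\rho_b(y-z)(g_z+g_y)\cdot\omega(G\,j_z\times s_y)
=\sum_z\omega(G\,j_z\cdot Q_z)-\omega(\dot GY).
\end{equation}
Only $O(r)$ values of $z$ contribute. We treat the three terms in turn.

On the left we use Lemma \ref{const} with $|W|\le Cb$. As $P_W$ commutes with the
total spin in $W$, we have $\|[P_W,G]\|\le Cb^2/r^2$. By Lemma \ref{energy},
\[
|\omega(GE_{z,y})|\le C\|(1-P_W)G^*\Omega\|\,\|(1-P_W)\Omega\|\le Cb^4(\en+r^{-4}).
\]
We may therefore replace $j_z\times s_y$ by $\sum_vc_vs_{z+v}$. After this
replacement the coefficient of $s_x$ is $-2r^{-1}g'(x/r)+O(b/r^2)$, by Taylor's
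formula. So the left side of \eqref{yangian} is $-2\omega(GM_r(g'))+O(\eta)$.

The components of $Q_z$ are regular, with constants depending on $\delta$. Indeed,
$|rV_{z,y}|\le C_\delta$ and $|r\nabla_yV_{z,y}|\le C_\delta/r+C\rho_b(y-z)$. By
Lemma \ref{ibp} and \eqref{errors}, the first term on the right of \eqref{yangian}
is $\ell^{-1}\sum_z\omega(\cD_z\cdot(GQ_z))+O_\delta(\eta)$. Moreover
$\sum_y|V_{z,y}-2\rho_a(y-z)g_z|\le C\delta$. So we may replace $V_{z,y}$ by
$2\rho_a(y-z)g_z$ in this expression, with an error $O(\delta r/\ell)$.

Finally, $r^{-2}Y$ is regular, and the moduli of its coefficients add up to
$O(\delta)$. Also $\dot M_r(f)=-r^{-1}\sum_z(f_{z+1}-f_z)\cdot j_z$. Hence
$\omega(\dot GY)$ is a sum of $O(r)$ terms $\omega(G_1j_z^cG_2\,r^{-2}Y)$ with
bounded coefficients, where $G_1,G_2$ are subproducts of $G$. By Lemma \ref{ibp} it
is $O(\delta r/\ell)+O_\delta(\eta)$.
\end{proof}

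\begin{proof}[Proof of Proposition \ref{static}]
The tensor-valued functions
$\omega(s^{a_1}_{\lfloor\ell x_1\rfloor}\cdots s^{a_n}_{\lfloor\ell x_n\rfloor})$
are uniformly bounded. Take a subsequence along which they have weak-$*$ limits
$C_n$ in $L^\infty(\R^n)$ for all $n$. We must show that $C_n$ is the $n$-point
function of $\mu$. It is rotation invariant. It is also symmetric under permutations
of the pairs $(a_i,x_i)$, because spins at different sites commute.

\emph{Step 1.} Use Proposition \ref{key} with $r=\ell$, and note that
$\cD_z\cdot(s_y\times g)=-2\cdot1_{y>z}\,s_y\cdot g$. Let $\beta\to\infty$ and then
$\delta\to0$. In both limits the functions against which the correlations are
integrated converge in $L^1$. We find that $C_{n+1}$ satisfies \eqref{system}, read
as a linear equation for the $(n+1)$-point function on $\R^{n+1}$. By symmetry there
is such an equation in every variable. Its coefficients are bounded, so $C_n$ is
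Lipschitz. The difference $\Delta_n$ between $C_n$ and the $n$-point function of
$\mu$ obeys $|\nabla\Delta_n|\le C|\Delta_n|$. By Gr\"onwall's inequality it suffices
to show $\Delta_n(0)=0$.

\emph{Step 2.} We show that $\tr C_2(0,0)=1$. Take smooth $\varphi_\pm$ of integral
one, supported in $\pm(1,2)$, and set
$c(r)=\sum_a\omega(M_r(\varphi_-\mathbf e_a)M_r(\varphi_+\mathbf e_a))$. Replacing
$r$ by $r/2$ amounts to replacing $\varphi_\pm$ by $2\varphi_\pm(2\,\cdot)$, and
$\varphi_\pm-2\varphi_\pm(2\,\cdot)$ is the derivative of a test function. The two
factors commute. So Proposition \ref{key} with $\delta=1$ gives
\[
|c(r)-c(r/2)|\le C\big(r/\ell+r^{-1/10}+(r\en)^{1/10}\big).
\]
Fix $0<\gamma<1$ and a large $R$, and sum this over dyadic scales from $\gamma\ell$
down to some $r_1\in[R,2R)$. We have $s_x\cdot s_y=1$ on $\ran P_W$ for distinct
$x,y\in W$. So Lemma \ref{energy} gives $c(r_1)=1+O(1/R)+o(1)$ as $\beta\to\infty$,
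as well as $\ell\en\to0$. Letting $\beta\to\infty$ and then $R\to\infty$,
\[
\Big|\iint\varphi_-(x)\varphi_+(y)\tr C_2(\gamma x,\gamma y)\,dx\,dy-1\Big|
\le C\gamma .
\]
Now let $\gamma\to0$ and use the continuity of $C_2$.

\emph{Step 3.} For $x\ne y$ the operator $1-s_x\cdot s_y$ is nonnegative. Hence
$|\omega(A(1-s_x\cdot s_y))|\le\|A\|\,\omega(1-s_x\cdot s_y)$ if $A$ acts on other
sites. This inequality passes to the limit. By Step 2, contracting two indices of
$C_{n+2}(0)$ gives $C_n(0)$. A symmetric $SO(3)$-invariant tensor vanishes if its
order is odd, and is determined by its complete contraction otherwise. So $C_n(0)$
is the $n$-th moment of the uniform distribution on $\Sp$, and $\Delta_n(0)=0$.
\end{proof}

\section{Analysis of the effective generator}\label{sec:classical}

The Liouville operator of \eqref{LL} is the derivation $L$ on $\cP$ with
$L\scp fm=-J(f')$. Define the Poisson bracket on $\cP$ by
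$\{\scp fm,\scp gm\}=-\scp{f\times g}m$ and the Leibniz rule. Since
$\cD_x\scp fm=\int_x^\infty m\times f\,dy$, Lemma \ref{bm} gives
\begin{equation}\label{poisson}
\E[F\,LG]=\E\{F,G\}
\end{equation}
for $F\in\cP$ and linear $G$. The identity extends to all $G\in\cP$, because the
terms with second derivatives of $G$ cancel by antisymmetry. Thus
$\E[F\,LG]=-\E[G\,LF]$, so $L$ is a well-defined skew-symmetric operator in
$L^2(\mu)$. We denote its closure by $\bar L$.

\begin{theorem}\label{flow}
The operator $\bar L$ is skew-adjoint. There are $\mu$-preserving maps $\Phi_t$ of
$C(\R;\Sp)$ with $e^{t\bar L}F=F\circ\Phi_t$. The process $\Phi_t(m)$ is an
equilibrium solution of \eqref{LL}, and every equilibrium solution satisfies
$m_t=\Phi_t(m_0)$ almost surely, for each $t$.
\end{theorem}

We shall use the chain rule in the following form. If $X_1,\dots,X_n\in D(\bar L)$
are real and bounded and $F\in C^1(\R^n)$, then
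\begin{equation}\label{chain}
F(X)\in D(\bar L),\qquad\bar LF(X)=\textstyle\sum_i\partial_iF(X)\,\bar LX_i .
\end{equation}
For $X_i\in\cP$ this follows by approximating $F$ by polynomials in
$C^1_{\rm loc}$. In general we may assume that $F$ has compact support, and
approximate the $X_i$ by elements of $\cP$ in the graph norm and almost surely.

\subsection{A B\"acklund transformation}
For $p,v\in\R^3$ let $R_pv=(v\cdot p)p+p\times v$. If $|p|=1$, this is the rotation
by $\pi/2$ about $p$. Fix $\varepsilon>0$ and consider, for $p(x)\in\Sp$,
\begin{equation}\label{back}
\varepsilon p'=m-\tilde m,\qquad\tilde m=R_pm,\qquad u=m\cdot p .
\end{equation}
The first equation is the projective form of the Lax equation of \cite{Takh}. To see
this, let $\sigma(v)=\sum_av^a\sigma^a$ with the Pauli matrices $\sigma^a$, and
define $T(x,y)\in SL_2(\CC)$ by
\[
\partial_xT(x,y)=\lambda\,\sigma(m(x))\,T(x,y),\qquad T(y,y)=1,\qquad
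\lambda=\frac{1-i}{2\varepsilon}.
\]
For a nonzero matrix or column vector $A$, define $\Psi(A)\in\R^3$ by
$AA^*/\tr(AA^*)=\frac12(1+\sigma(\Psi(A)))$. If $\pi=\Psi(A)$, $z\in\CC$ and
$v\in\R^3$, then the Pauli relations give
\begin{equation}\label{moebius}
\frac d{dt}\Psi(e^{tz\sigma(v)}A)\Big|_{t=0}
=2\operatorname{Re}z\,\big(v-(v\cdot\pi)\pi\big)-2\operatorname{Im}z\;v\times\pi .
\end{equation}
For $z=\lambda$ the right side is $\varepsilon^{-1}(1-R_\pi)v$.

\begin{proposition}\label{burke}
Almost surely, $\|T(x,y)\|\to\infty$ and $\Psi(T(x,y))$ converges to a limit
$p(x)\in\Sp$ as $y\to-\infty$, locally uniformly in $x$. The process $p$ is adapted
and solves \eqref{back}. The law of $(m(x),p(x))$ is proportional to
$e^{2u/\varepsilon}dm\,dp$, and $\tilde m$ has law $\mu$.
\end{proposition}

\begin{proof}
Equation \eqref{back} defines a diffusion $(m,p)$ on $\Sp\times\Sp$ with smooth
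coefficients. Put $\Theta=\varepsilon^{-1}(m+p\times m)$. Then
$\varepsilon\Theta\times m=um-p$ and $\varepsilon\Theta\times p=m-R_pm$. So the
generator is $\mathcal S+\mathcal X$, where
\[
\mathcal S=\tfrac12\Delta_m+\varepsilon^{-1}(p-um)\cdot\nabla_m,\qquad
\mathcal X=(\Theta\times m)\cdot\nabla_m+(\Theta\times p)\cdot\nabla_p .
\]
The operator $\mathcal S$ is symmetric for the measure $e^{2u/\varepsilon}dm\,dp$.
The field $\mathcal X$ preserves $u$, and its divergence is
$(2u-2u)/\varepsilon=0$, so it is antisymmetric. Hence the measure is invariant. Take
the stationary process indexed by $x\in\R$. Its first component has law $\mu$, and
the reversed process has generator $\mathcal S-\mathcal X$.

We express this generator in the coordinates $(\tilde m,p)$. For fixed $p$, the map
$m\mapsto\tilde m$ is an isometry preserving $u$, so $\mathcal S$ keeps its form. As
$\tilde m$ is a rotation covariant function of $(m,p)$, we have
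$\mathcal X\tilde m=\Theta\times\tilde m$. From
$\varepsilon\Theta=\tilde m-p\times\tilde m$ we get
$\varepsilon\Theta\times\tilde m=p-u\tilde m$. Therefore
\[
\mathcal S-\mathcal X=\tfrac12\Delta_{\tilde m}-(\Theta\times p)\cdot\nabla_p .
\]
Thus $x\mapsto\tilde m(-x)$ is a stationary Brownian motion, and $\tilde m$ has law
$\mu$.

It remains to identify $p$. Choose a unit vector $\psi\in\CC^2$ with
$\Psi(\psi)=p(y)$. By \eqref{moebius}, $\Psi(T(x,y)\psi)=p(x)$, and
$|T(x,y)\psi|^2=\exp(\varepsilon^{-1}\int_y^xu)$. The process $u$ is a reversible
diffusion on $[-1,1]$ with Dirichlet form proportional to
$\int(1-u^2)|\varphi'|^2e^{2u/\varepsilon}du$. So it is ergodic, and $\E u>0$. Hence
$\|T(x,y)\|\ge|T(x,y)\psi|\to\infty$. Let $\xi$ be the top left singular vector of
$T=T(x,y)$. Since $\det T=1$, the component of $T\psi$ orthogonal to $\xi$ has norm
at most one. So both $\Psi(T)$ and $p(x)=\Psi(T\psi)$ are $\Psi(\xi)+o(1)$.
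\end{proof}

We now define
\[
(B_\varepsilon m)(x)=\tilde m(x+\varepsilon),\qquad UF=F\circ B_\varepsilon,\qquad
\tau=\varepsilon^2/2 .
\]
By Proposition \ref{burke}, $U$ is a multiplicative isometry of $L^2(\mu)$. The next
two results say that it is a time step of length $\tau$ for \eqref{LL}, and that it
commutes exactly with $\bar L$.

\begin{proposition}\label{step}
For $F\in\cP$, $\tau^{-1}(UF-F)\to LF$ in $L^2(\mu)$ as $\varepsilon\to0$.
\end{proposition}

\begin{proof}
By telescoping products it suffices to take $F=\scp fm$. Put
$v=1-u=\frac12|m-p|^2$. By Proposition \ref{burke}, $m-p$ is $O(\varepsilon^{1/2})$
in every $L^s$ with $s<\infty$. Equation \eqref{back} gives
\[
\varepsilon p'=(m-p)+vp+m\times p,\qquad
\varepsilon\,m\times p'=(m-p)-vm-(1-v)\,m\times p .
\]
Adding these,
\[
2(m-p)\,dx=\varepsilon\,d(p+m\times p)+\varepsilon\,p\times dm
+v\,(m-p-m\times p)\,dx .
\]
Integrate against a test function $g$, and integrate the first term by parts.
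Replacing $p$ by $m$ on the right, with the It\^o isometry for the second term, we
obtain
\[
\scp g{p-m}=\tfrac\varepsilon2\big(\scp{g'}m-J(g)\big)+O(\varepsilon^{3/2}).
\]
With $f_\varepsilon=f(\cdot-\varepsilon)$ it follows that
\[
UF=\scp{f_\varepsilon}m+\varepsilon\scp{f'_\varepsilon}p
=\scp{f_\varepsilon+\varepsilon f_\varepsilon'+\tau f_\varepsilon''}m
-\tau J(f_\varepsilon')+O(\varepsilon^{5/2})
=F+\tau LF+O(\varepsilon^{5/2}).\qedhere
\]
\end{proof}

\begin{proposition}\label{commute}
$U$ maps $D(\bar L)$ into itself, and $\bar LU=U\bar L$ on $D(\bar L)$.
\end{proposition}

\begin{proof}
Proposition \ref{lax} in the appendix shows that $\scp gp\in D(\bar L)$ and
\begin{equation}\label{Lp}
\varepsilon\bar L\scp gp=\int g\cdot(1-R_p)\,dJ-\frac2\varepsilon\scp g{m-up}.
\end{equation}
On the other hand, \eqref{back} gives
$d\tilde m=R_p\,dm+2\varepsilon^{-1}(p-u\tilde m)\,dx$. Since
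$\tilde m\times p=m-up$, we get
\[
\tilde m\times d\tilde m=R_p\,dJ+2\varepsilon^{-1}(m-up)\,dx .
\]
It\^o integrals are limits in probability of Riemann sums, so
$\int g\cdot(\tilde m\times d\tilde m)=J(g)(\tilde m)$. Thus \eqref{Lp} says that
$\varepsilon\bar L\scp gp=J(g)(m)-J(g)(\tilde m)$. As
$\scp f{\tilde m}=\scp fm+\varepsilon\scp{f'}p$, we find
$\bar L\scp f{\tilde m}=-J(f')(\tilde m)$. This is $\bar LUF=ULF$ for linear $F$. It
extends to $\cP$ by \eqref{chain}, and to $D(\bar L)$ by closure.
\end{proof}

\subsection{Proof of Theorem \ref{flow}}
Let $G\in L^2(\mu)$ be orthogonal to $(1-L)\cP$, so that
$\scp G{\bar LX}=\scp GX$ for all $X\in D(\bar L)$. Fix $F\in\cP$ and put
$a_n=\scp G{U^nF}$. By Proposition \ref{commute}, $\scp G{U^nLF}=a_n$. Hence
\[
a_{n+1}=(1+\tau)a_n+\tau d_n,\qquad|d_n|\le\|G\|\,\|\tau^{-1}(UF-F)-LF\| .
\]
The sequence $(a_n)$ is bounded. Therefore
$a_0=-\tau\sum_{n\ge0}(1+\tau)^{-n-1}d_n$, and $|a_0|\le\sup_n|d_n|$. By Proposition
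\ref{step} this bound tends to zero with $\varepsilon$. So $G\perp\cP$ and $G=0$.
The unitary induced by $m\mapsto-m$ preserves $\cP$ and anticommutes with $L$, so
$(1+L)\cP$ is dense as well. Thus $\bar L$ is skew-adjoint.

By Proposition \ref{commute}, $U$ commutes with $e^{t\bar L}$. For $t\ge0$,
$n=\lfloor t/\tau\rfloor$ and $F\in\cP$ we therefore have
\[
\|U^nF-e^{n\tau\bar L}F\|\le n\|UF-e^{\tau\bar L}F\|\to0\qquad(\varepsilon\to0).
\]
The paths $B_\varepsilon^nm$ all have law $\mu$, so they are tight, and their
pairings with test functions converge in $L^2$. Hence they converge in probability
in $C(\R;\Sp)$. The limit $\Phi_t(m)$ has law $\mu$, and
$e^{t\bar L}F=F\circ\Phi_t$. For $t<0$ put $\Phi_t(m)=-\Phi_{-t}(-m)$. Strong
continuity of the group and the identity
$e^{t\bar L}F-F=\int_0^te^{s\bar L}LF\,ds$ show that $\Phi_t(m)$ is an equilibrium
solution.

Let $(m_t)$ be any equilibrium solution. The maps $I_sF=F(m_s)$ are isometries on
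$L^2(\mu)$, strongly continuous in $s$. By the equation and the product rule,
$I_tF-I_0F=\int_0^tI_s\bar LF\,ds$ for $F\in\cP$, and hence for $F\in D(\bar L)$.
So $s\mapsto I_se^{(t-s)\bar L}F$ has derivative zero. This gives
$F(m_t)=F(\Phi_t(m_0))$ for all $F\in\cP$, and completes the proof. \qed

\section{Proof of Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and uniqueness are contained in Theorem \ref{flow}. Let
$\cL=i\ell^2K/D$, a skew-adjoint operator in $\mathcal H_\beta$. All limits below are
for $\beta\to\infty$.

\emph{Step 1: comparing the Hilbert spaces.} Let $A$ denote a fixed noncommutative
polynomial in the operators $M_\ell(f)$, and $A^{\rm cl}\in\cP$ the same polynomial
in the $\scp fm$. By Proposition \ref{static},
$\scp{A_1\Omega}{A_2\Omega}\to\scp{A_1^{\rm cl}}{A_2^{\rm cl}}$. For
$\xi_\beta\in\mathcal H_\beta$ and $F\in L^2(\mu)$, write $\xi_\beta\to F$ if
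\[
\limsup\|\xi_\beta\|\le\|F\|\qquad\text{and}\qquad
\scp{A\Omega}{\xi_\beta}\to\scp{A^{\rm cl}}F\quad\text{for all }A .
\]
Equivalently, for each $\delta>0$ there is an $A$ with $\|F-A^{\rm cl}\|<\delta$ and
$\limsup\|\xi_\beta-A\Omega\|<\delta$. This convergence respects linear combinations
and inner products. For uniformly bounded operators, write $Z_\beta\to Z$ if
$\xi_\beta\to F$ implies $Z_\beta\xi_\beta\to ZF$. It suffices to check this for $F$
in a dense set, and for one family $\xi_\beta\to F$ for each such $F$. In particular,
$M_\ell(f)$ converges to multiplication by $\scp fm$.

\emph{Step 2: the generator on linear observables.} Let $M=M_\ell(f)$, $F=\scp fm$
and $B=\ell^2\dot M$, so that $\cL M\Omega=B\Omega$. The spin commutation relations
give $iS\ell\,[M_\ell(g),M_\ell(f)]=-M_\ell(g\times f)$. By \eqref{kms},
Proposition \ref{static} and \eqref{poisson},
\begin{equation}\label{weak}
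(A,B)=iS\ell\,\omega([A^*,M])\to\E\{\overline{A^{\rm cl}},F\}=\scp{A^{\rm cl}}{LF}.
\end{equation}
Also $(B,B)=SD^{-1}\ell^3\sum_x\omega([M,[h_x,M]])$. Since both $h_x$ and $\omega$
are rotation invariant, in the $x$-th term we may subtract the constant $f(x/\ell)$
from $f$ in both factors $M$. With $X=\sum_{v=0}^qvs_v$, Taylor's formula gives
\[
(B,B)=\frac S{D\ell}\sum_x
\omega\big([f'(x/\ell)\cdot X,[h,f'(x/\ell)\cdot X]]\big)+O(1/\ell).
\]
By Lemma \ref{energy} and rotation invariance, the restriction of $\omega$ to
$[0,q]$ converges to the uniform mixture of the rotations of $\up$. In the state
polarized along $n\in\Sp$, the expectation of $[a\cdot X,[h,a\cdot X]]$ is
$2\langle(a\cdot X)h(a\cdot X)\rangle=\frac DS|a\times n|^2$, by the definition of
$D$. Together with \eqref{ito} this yields
\begin{equation}\label{norm}
(B,B)\to\frac23\int|f'|^2\,dx=\|LF\|^2 .
\end{equation}

To pass from the Duhamel product to the inner product of $\mathcal H_\beta$, we
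average over times of order $\beta$. Put
\[
\widehat M=(4\pi)^{-1/2}\int e^{-s^2/4}\alpha_{\beta s}(M)\,ds,\qquad\text{so that}
\qquad\widehat M\Omega=e^{-(\beta K)^2}M\Omega .
\]
Lemma \ref{ibp} with $r=b=\ell$ gives $\beta\cE(A)\le C/\ell$. From
$|1-e^{-\zeta^2}|\le C|\zeta|w(\zeta)$ and \eqref{kms} we get
$\|(\widehat M-M)\Omega\|\to0$. From
$|e^{-\zeta^2}w(\zeta)^{-2}-1|\le C|\zeta|$ we get
\[
|\scp{A\Omega}{\cL\widehat M\Omega}-(A,B)|^2\le C\beta\,\cE(A)\,(B,B)\to0 .
\]
As $B=B^*$, the spectral measure $\varsigma$ of $\beta K$ in $B\Omega$ satisfies
$\varsigma(-d\zeta)=e^{-\zeta}\varsigma(d\zeta)$. We have
$e^{-\zeta}w(-\zeta)^2=w(\zeta)^2$, and
$e^{-2\zeta^2}(1+e^{-\zeta})\le2w(\zeta)^2$ because
$\frac\zeta2\coth\frac\zeta2\le1+\zeta^2/12$. Hence
\[
\|\cL\widehat M\Omega\|^2=\int e^{-2\zeta^2}d\varsigma\le\int w^2\,d\varsigma=(B,B).
\]
With \eqref{weak} and \eqref{norm} we conclude that $\cL\widehat M\Omega\to LF$.

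\emph{Step 3: the generator on polynomials.} The element $\widehat M$ is entire
analytic for $\alpha$, and $\|\alpha_{\pm i\beta/2}(\widehat M)\|\le e^{1/16}\|M\|$.
A KMS state satisfies
\[
\|XN\Omega\|\le\|\alpha_{-i\beta/2}(N)\|\,\|X\Omega\|
\]
for all $X$ and all analytic $N$. Indeed, by modular theory \cite{BR},
$N\Omega=N'\Omega$ for an element $N'$ of the commutant with that norm. So right
multiplication $X\Omega\mapsto X\widehat M\Omega$ is uniformly bounded. It converges
to multiplication by $F$, because $A\widehat M\Omega=AM\Omega+o(1)$. By induction,
\[
\widehat M_1\cdots\widehat M_n\Omega\to F_1\cdots F_n\qquad
\text{for }M_i=M_\ell(f_i),\ F_i=\scp{f_i}m .
\]
Testing on these families shows that left multiplication by $\widehat M$ also
converges to multiplication by $F$. By the Leibniz rule,
$\cL\widehat M_1\cdots\widehat M_n\Omega$ is a sum of $n$ terms. The $i$-th arises
from $\cL\widehat M_i\Omega$ by left and right multiplications with the other
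factors. Using Step 2 and linearity, we obtain for each $G\in\cP$ vectors
$\xi_\beta\in D(\cL)$ with
\begin{equation}\label{graph}
\xi_\beta\to G,\qquad\cL\xi_\beta\to LG .
\end{equation}

\emph{Step 4: the evolution.} By \eqref{graph}, the contraction $(1\mp\cL)^{-1}$
maps a family converging to $(1\mp L)G$ to a family converging to $G$. By Theorem
\ref{flow} the sets $(1\mp L)\cP$ are dense, so
$(1\mp\cL)^{-1}\to(1\mp\bar L)^{-1}$. The functions $\varphi\in C_0(i\R)$ with
$\varphi(\cL)\to\varphi(\bar L)$ form a closed algebra. By the Stone--Weierstrass
theorem it is all of $C_0(i\R)$. The function $e^{tz}/(1-z)$ depends continuously on
$t$ in $C_0(i\R)$. Applying it to $(1-\cL)\xi_\beta$, we find that
$e^{t_\beta\cL}\to e^{t\bar L}$ whenever $t_\beta\to t$.

The expectation on the left of \eqref{conv} equals
\[
\scp\Omega{M_1e^{(t_2-t_1)\cL}M_2\cdots e^{(t_n-t_{n-1})\cL}M_n\Omega}.
\]
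It therefore converges, locally uniformly in the times, to
$\scp1{F_1e^{(t_2-t_1)\bar L}F_2\cdots e^{(t_n-t_{n-1})\bar L}F_n}$. By Theorem
\ref{flow} this is $\E\prod_iF_i\circ\Phi_{t_i}$.
\end{proof}

It remains to derive the statements about the structure factor.

\begin{proof}[Proof of Corollary \ref{cor}]
By uniqueness, $\Phi_t$ commutes with translations. So the field $m_t(x)$ is
stationary in $(x,t)$, and $\Sigma$ is well defined. Let
$\hat\varphi(k)=\int\varphi(x)e^{ikx}dx$. For real $\varphi\in C_c^\infty(\R)$,
Poisson summation gives
\[
\sum_a\omega\big(M(\varphi(\cdot-x)\mathbf e_a,t)\,M(\varphi\mathbf e_a,0)\big)
=\int e^{i(kx-\nu t)}|\hat\varphi(k)|^2\,d\Sigma_\beta+o(1),
\]
since $\Sigma_\beta$ has mass $1+1/S$. By Theorem \ref{main} and L\'evy's continuity
theorem, $|\hat\varphi|^2\Sigma_\beta\to|\hat\varphi|^2\Sigma$ weakly. This proves
vague convergence. For complex $\varphi$, \eqref{ito} gives
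$\int\nu^2|\hat\varphi|^2d\Sigma=\|\int\varphi'\,dJ\|^2=2\int|\varphi'|^2$. The
formula for the second moment follows. By the triangle inequality it implies the
lower bound in \eqref{width}, and the upper bound for $|k|\le1$.

By symmetry it remains to treat $k\ge1$. Take $\varphi\in C_c^\infty(\R;\CC)$ with
$\|\varphi\|_2=1$ and $\|\varphi''+k^2\varphi\|_2\le1$. Let
$n(x)=k\int\chi(k(x-y))m(y)\,dy$, where $\chi\in C_c^\infty(0,1)$ has integral one.
Then $n$ is adapted and, at each point,
\[
n-m=O(k^{-1/2}),\qquad n'=O(k^{1/2}),\qquad n''=O(k^{3/2}),\qquad Ln=O(k^{3/2}).
\]
Consider the vectors $Z_1=\int\varphi\,dm$ and $Z_2=\int\varphi\,n\times dm$. After
an integration by parts they are linear and quadratic in $m$, with smooth compactly
supported kernels. Approximating the kernel by sums of tensor products shows that
they lie in $D(\bar L)$, with
\[
\bar LZ_1=\int\varphi''\,dJ,\qquad
\bar LZ_2=\int\varphi\,(Ln)\times dm+\int(\varphi n)''\times dJ .
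\]
We estimate martingale terms by the It\^o isometry. For the drift terms, let $V(x)$
be a stationary, rotation covariant vector field determined by $m|_{[x-1,x]}$. Then
$\E[V(x)|\cF_{x-1}]$ is a multiple of $m(x-1)$, so the covariance of $V$ decays
exponentially and $\|\int\psi V\,dx\|\le C\|\psi\|_2\|V(0)\|$. We also use
$m\times dJ=-dm-m\,dx$ and $k^2\int\varphi m\,dx=\int\varphi'\,dm+O(1)=O(k)$. The
result is
\[
\bar LZ_1=-k^2Z_2+O(k^{3/2}),\qquad\bar LZ_2=k^2Z_1+O(k^{3/2}).
\]
So $(\bar L\mp ik^2)(Z_1\pm iZ_2)=O(k^{3/2})$, and hence
$(|\bar L|-k^2)Z_1=O(k^{3/2})$. Since
$\int|\hat\varphi(\kappa)|^2(\kappa^2-k^2)^2d\kappa\le2\pi$, it follows that
\[
\int|\hat\varphi(\kappa)|^2\frac{\kappa^2}{1+\kappa^2}
\int(|\nu|-\kappa^2)^2\,\Sigma^\kappa(d\nu)\,d\kappa\le Ck^3 .
\]
Choose $\varphi=R^{-1/2}\varphi_0(x/R)e^{-ikx}$ with $\varphi_0\ge0$ and let
$R\to\infty$. Lebesgue's differentiation theorem gives the upper bound in
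\eqref{width}.
\end{proof}

\appendix
\section{The Lax equation for Brownian paths}\label{app}

For smooth solutions of \eqref{LL}, formula \eqref{Lp} is the time part of the Lax
pair. We show that it holds for the closure of $L$. Throughout, $\varepsilon$ is
fixed.

\begin{proposition}\label{lax}
For $g\in C_c^\infty(\R;\R^3)$ we have $\scp gp\in D(\bar L)$, and \eqref{Lp} holds.
\end{proposition}

Let $\varrho_\eta=\eta^{-1}\varrho(\cdot/\eta)$, where $\varrho\ge0$ is smooth, even,
supported in $[-1,1]$ and of integral one. Let $\mathbf J$ be a continuous primitive
of $dJ$. Put
\[
m_\eta=\varrho_\eta*m,\qquad j_\eta=(\varrho_\eta*\mathbf J)',\qquad
d_\eta=m_\eta'+m_\eta\times j_\eta .
\]
The components of $m_\eta(x)$ belong to $\cP$, and $Lm_\eta=j_\eta'$.

\begin{lemma}\label{defect}
$\int_y^xd_\eta(z)\,dz\to0$ in $L^2(\mu)$ as $\eta\to0$, locally uniformly in $x,y$.
\end{lemma}

\begin{proof}
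With $n=m(z-\eta)$, \eqref{ito} gives
\[
d_\eta(z)=(m_\eta(z)-n)\times j_\eta(z)
-\int\varrho_\eta(z-s)\,(m(s)-n)\times dJ(s)-m_\eta(z).
\]
The two factors in the first term are $O(\eta^{1/2})$ and $O(\eta^{-1/2})$ in $L^4$.
With the It\^o isometry for the second term, $\|d_\eta(z)\|\le C$.

The vector $d_\eta(z)$ is a rotation covariant function of $m|_{[z-\eta,z+\eta]}$.
Hence $\E[d_\eta(z)|\cF_{z-\eta}]=c_\eta\,m(z-\eta)$ for a constant $c_\eta$.
Reflecting the path about $z$ preserves $\mu$ and changes the sign of $d_\eta(z)$,
as one sees from Riemann sums for $J$. Therefore
\[
2c_\eta=\E\big[d_\eta(z)\cdot(m(z-\eta)-m(z+\eta))\big]=O(\eta^{1/2}).
\]
So $\E[d_\eta(z)\cdot d_\eta(z')]$ is bounded, and is $O(\eta^{1/2})$ for
$|z-z'|>2\eta$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lax}]
\emph{Step 1.} Define $T_\eta$ like $T$, with $m_\eta$ in place of $m$. On compact
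sets, $T_\eta$ and its first derivatives obey deterministic bounds uniform in $\eta$,
and $T_\eta\to T$ in $C^1$. The Dyson series of $T_\eta$ converges in the graph norm
of $\bar L$, and gives
\[
\bar LT_\eta(x,y)=\lambda\int_y^xT_\eta(x,z)\,\sigma(j_\eta'(z))\,T_\eta(z,y)\,dz .
\]
Let $V_\eta=\lambda\sigma(j_\eta)-\varepsilon^{-2}\sigma(m_\eta)$. Since
$2i\lambda^2=\varepsilon^{-2}$ and $[\sigma(a),\sigma(b)]=2i\sigma(a\times b)$,
\[
\lambda\sigma(j_\eta')=V_\eta'-\lambda[\sigma(m_\eta),V_\eta]
+\varepsilon^{-2}\sigma(d_\eta).
\]
The first two terms on the right contribute the $z$-derivative of
$T_\eta(x,z)V_\eta(z)T_\eta(z,y)$ to the integrand. For the last term we integrate
by parts and use Lemma \ref{defect}. Thus, in $L^2$ and locally uniformly in $x,y$,
\begin{equation}\label{zero}
\bar LT_\eta(x,y)=V_\eta(x)T_\eta(x,y)-T_\eta(x,y)V_\eta(y)+o(1).
\end{equation}

\emph{Step 2.} Take $\chi\in C_c^\infty(0,1)$ of integral one and, for large $N$,
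put
\[
X_N=\iint\chi(y+N)\,g(x)\cdot\pi(x,y)\,dx\,dy,\qquad\pi(x,y)=\Psi(T(x,y)).
\]
Define $X_{N,\eta}$ in the same way from $T_\eta$, and compute $\bar LX_{N,\eta}$ by
\eqref{chain} and \eqref{zero}. The current enters through integrals
$\int\phi_\eta\cdot j_\eta$, where the random functions $\phi_\eta$ have a fixed
compact support and converge boundedly in $C^1$ to some $\phi$. Such integrals
converge in $L^2$ to $-\int\phi'\cdot\mathbf J$. We denote this limit by
$\int\phi\cdot dJ$; it is the It\^o integral when $\phi$ is adapted. As $\bar L$ is
closed, $X_N\in D(\bar L)$. By \eqref{moebius},
\begin{equation}\label{LXN}
\bar LX_N=\int\chi(y+N)\Big[\frac1\varepsilon\int g\cdot(1-R_\pi)\,dJ
-\frac2{\varepsilon^2}\scp g{m-(m\cdot\pi)\pi}\Big]dy-\mathcal R_N ,
\end{equation}
where $\mathcal R_N$ is the contribution of the term $T_\eta V_\eta(y)$ in
\eqref{zero}.

\emph{Step 3.} For $T\in SL_2(\CC)$, the first and second derivatives of
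$A\mapsto\Psi(TA)$ at $A=1$ are $O(\|T\|^{-2})$. Indeed, by the singular value
decomposition, $\Psi(TA)$ is a fixed rotation of
$\Psi(\operatorname{diag}(1,s)U_0A)$, with $U_0$ unitary and $s=\|T\|^{-2}$. This is
smooth in $(s,U_0,A)$ for $0\le s\le1$ and $A$ near $1$, and it does not depend on
$A$ when $s=0$. Since $\partial_yT=-\lambda T\sigma(m(y))$, an integration by parts
in $y$ gives
\[
|\mathcal R_N|\le C\sup_{x,y}\|T(x,y)\|^{-2}\,
\Big(1+\sup_y|\mathbf J(y)-\mathbf J(-N)|\Big),
\]
where $x\in\operatorname{supp}g$ and $y\in[-N,1-N]$. The first supremum is at most
one and tends to zero almost surely, by Proposition \ref{burke}. The last factor has
a finite fourth moment independent of $N$. So $\mathcal R_N\to0$ in $L^2$.

By Proposition \ref{burke} and the equation
$\varepsilon\partial_x\pi=(1-R_\pi)m$, we have $\pi(\cdot,y)\to p$ boundedly in
$C^1_{\rm loc}$ as $y\to-\infty$. Hence $X_N\to\scp gp$ in $L^2$, and $\varepsilon$
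times \eqref{LXN} converges in $L^2$ to the right side of \eqref{Lp}. Closedness of
$\bar L$ finishes the proof.
\end{proof}

\end{document}
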